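\documentclass{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\Qb}{\overline{\mathbb Q}_p}\newcommand{\bG}{\bar G}\newcommand{\bK}{\bar K}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}
\newcommand{\sK}{\mathsf K}\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
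\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Non-vanishing of triple product $p$-adic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unbalanced triple product $p$-adic $L$-function of three Hida
families is non-zero, provided that the finite local signs are $+1$ and the two
non-dominant families have no complex multiplication. We deduce this from a
theorem on complex $L$-values: for a fixed $p$-ordinary newform $f$, and subject
to the sign conditions, $L(1/2,f\times g\times h)\neq0$ for almost all pairs
$(g,h)$ of fixed unbalanced weights and level $Np^n$, with a power saving in the
number of exceptions. The proof combines Ichino's formula and Ratner's theorem
with the $p$-adic interpolation of Petersson inner products.
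\end{abstract}
\maketitle

\section{Introduction}

Three Hida families $\mathbf f,\mathbf g,\mathbf h$ determine a $p$-adic
$L$-function $\cL^{\mathbf f}$ in three variables. It interpolates square roots
of central triple product $L$-values at the points where the weight of
$\mathbf f$ is at least the sum of the other two. The construction goes back to
Harris--Tilouine \cite{HT} and Darmon--Rotger \cite{DR14}. Exact interpolation
formulas were derived from Ichino's formula \cite{Ich} by Collins \cite{Col},
when two of the families have complex multiplication, and by Hsieh \cite{Hsi}
for general families. The function $\cL^{\mathbf f}$ is also the image of a
family of diagonal cycle classes under Perrin-Riou's logarithm (\cite{DR22},
\cite{BSV}). To use either object in Iwasawa theory one needs to know that it is
not identically zero. The interpolation formula does not show this, because
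every value that it involves is central. This paper proves that
$\cL^{\mathbf f}\ne0$ when $\mathbf g$ and $\mathbf h$ have no complex
multiplication and the finite local signs are $+1$. This is a triple product
analogue of Greenberg's conjecture on generic non-vanishing in Hida families
\cite{Gre}.

As far as we know, non-vanishing was previously available in two situations:
when a non-zero specialization could be exhibited, and when the $L$-function
factors, as in \cite{Col} and \cite{Hsi}, so that results on anticyclotomic
twists like \cite{Vat} and \cite{Cor} apply. On the complex side, the first
moments computed by Feigon--Whitehouse \cite{FW} and Guan \cite{Gua} produce
non-zero central values, but not a positive proportion of them. We show that,
with one ordinary form fixed, almost all central values in the depth aspect are
non-zero.

\subsubsection*{Notations and conventions.}
We fix an odd prime $p$ and an isomorphism $\C\simeq\Qb$. The letter $q$ denotes
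a prime other than $p$, and $\Q_N=\prod_{q\mid N}\Q_q$. We put $G=\GL_2$,
$\bG=\PGL_2$ and $[G]=\bG(\Q)\backslash\bG(\A)$, and a bar over a subgroup
denotes its image in $\bG$. Haar measures give volume $1$ to $[G]$ and to the
standard maximal compact subgroups at finite places. We write
$u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and
$a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$, and $\psi$ is
the standard character of $\A/\Q$. We let $K_0=G(\Z_p)$, and $K_n$ is its
principal congruence subgroup of level $p^n$.

Our cuspidal representations $\pi$ are unitary and generated by holomorphic
newforms of weight at least $2$, so they are tempered everywhere. Put
$d_n(\pi)=\dim\pi_p^{K_n}$. For $n\ge1$ the local classification (see
\cite{Cas}) gives
\begin{equation}\label{eq:dn}
d_n(\pi)=0\qquad\text{or}\qquad(p-1)p^{n-1}\le d_n(\pi)\le(p+1)p^{n-1}.
\end{equation}

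\subsubsection*{The central values.}
Throughout the paper we fix:
\begin{itemize}
\item A $p$-ordinary newform $f$ of weight $k$, with representation $\pi_0$ and
central character $\omega_0$.
\item Weights $k_1,k_2\ge2$ such that $k=k_1+k_2+2m$ for an integer $m\ge0$.
\item An integer $N$ prime to $p$ and divisible by the prime-to-$p$ level of $f$.
\item Finite order characters $\omega_1,\omega_2$ with $\omega_1\omega_2=\omega_0$.
\end{itemize}
As $k>2$, the representation $\pi_{0,p}$ is a principal series
$\pi(\mu_1,\mu_2)$ in which $\mu_1$ is unramified, $\mu_1\ne\mu_2$, and
$\alpha_f=p^{(k-1)/2}\mu_1(p)$ is a $p$-adic unit.

Let $\cA_i$ be the set of cuspidal representations of weight $k_i$, central
character $\omega_i$ and conductor dividing $Np^\infty$. We assume that it is
non-empty. For $(\pi_1,\pi_2)\in\cA_1\times\cA_2$ put
\[ L(\pi_1,\pi_2)=L(1/2,\pi_0^\vee\times\pi_1\times\pi_2). \]
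We call the pair \emph{admissible} if the local root number is $+1$ at every
finite place $v$. By Prasad \cite{Pra} this means that
$\Hom_{G(\Q_v)}(\pi_{1,v}\otimes\pi_{2,v},\pi_{0,v})\ne0$, which is automatic
unless all three representations are discrete series at $v$.

For $Y\subset\cA_i$ let $Y(n)=\{\pi\in Y:d_n(\pi)>0\}$. For large $n$ these are
the members of $Y$ with conductor dividing $Np^{2n}$, so
$|\cA_i(n)|\asymp p^{2n}$. We say that $Y$ is \emph{thin} if $|Y(n)|=O(p^n)$.
We say that it is \emph{thick} if
$\sum_{\pi\in Y}(d_n(\pi)-d_{n-1}(\pi))\gg p^{3n}$ for all large $n$, which is a
positive density condition.

\subsubsection*{Ichino's formula on thick sets.}
In Section \ref{sec:thick} we show that, when the signs allow it,
$L(\pi_1,\pi_2)$ cannot vanish on a product of two thick sets. Ichino's formula
turns a sum of $L$-values over such a product into an integral of three kernels
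on $[G]\times[G]$. Nothing is known about the two sets beyond their density, but
Ratner's theorem shows that the kernel attached to $f$ is small away from Hecke
correspondences. What remains is an average of products of local Ichino
integrals, and we prove that it is positive. The use of Ratner's theorem for
non-vanishing originates with Vatsal \cite{Vat} and Cornut \cite{Cor}, who
applied it to CM points.

\subsubsection*{The $\Lambda$-adic theory.}
Section \ref{sec:zero} shows that the zero set of an element of the big Hecke
algebra is either thin or thick. This rests on the growth estimate of Harris
\cite{Har}, applied to completed homology as by Calegari and Emerton \cite{CE}.
Section \ref{sec:pet} shows that the vanishing of $L(\pi_1,\pi_2)$ is cut out by
such elements. Here we use Hida's method \cite{Hi88} without assuming $\pi_1$ or
$\pi_2$ to be ordinary, an idea developed by Loeffler \cite{Loe}, Fukunaga
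\cite{Fuk} and Marannino \cite{Mar}. Section \ref{sec:proofs} combines these
results. To reach Hida families we use Galois conjugation, in the manner of
Rohrlich \cite{Roh}, together with Hida's theorem on the growth of Hecke fields
\cite{Hi11}.

\subsubsection*{Our results.}
The first theorem concerns the whole of $\cA_1\times\cA_2$, which contains
$\asymp p^{4n}$ pairs of conductor dividing $Np^{2n}$.

\begin{thm}\label{thm:A}
Let $\cV$ be the set of admissible pairs in $\cA_1\times\cA_2$ with
$L(\pi_1,\pi_2)=0$.
\begin{enumerate}
\item The set $\cV\cap(\cA_1(n)\times\cA_2(n))$ has $O(p^{3n})$ elements.
\item For every $\pi_2$ outside a thin subset of $\cA_2$, the set
$\{\pi_1:(\pi_1,\pi_2)\in\cV\}$ is thin.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:B}
Let $\mathbf g,\mathbf h$ be primitive cuspidal Hida families without complex
multiplication, such that the prime-to-$p$ nebentypes of
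$f,\mathbf g,\mathbf h$ have trivial product. For all but finitely many
specializations $h$ of $\mathbf h$ of weight $k_2$, the following holds for all
but finitely many specializations $g$ of $\mathbf g$ of weight $k_1$. If
$\vartheta$ is a character of $p$-power conductor with
$\vartheta^2=\omega_f\omega_g\omega_h$, and all finite local root numbers of
$\pi_f\times\pi_g\times\pi_h\otimes\vartheta^{-1}$ are $+1$, then
\[ L(1/2,\pi_f\times\pi_g\times\pi_h\otimes\vartheta^{-1})\ne0. \]
\end{thm}

Hsieh \cite[Theorem A]{Hsi} constructs $\cL^{\mathbf f}$ under the following
hypotheses:
\begin{itemize}
\item The product of the three branch characters is an even power of the
Teichm\"uller character.
\item The greatest common divisor of the tame levels is squarefree.
\item All local root numbers at primes dividing the tame levels are $+1$.
\item The residual representation of $\mathbf f$ is absolutely irreducible and
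$p$-distinguished.
\end{itemize}

\begin{cor}\label{cor:C}
Under these hypotheses, suppose that $\mathbf g$ and $\mathbf h$ have no complex
multiplication. Then $\cL^{\mathbf f}\ne0$. Its restriction to any fixed
specialization of $\mathbf f$ of weight $k\ge4$ is also non-zero.
\end{cor}

Hence, wherever the reciprocity law of \cite{DR22} and \cite[Theorem A]{BSV}
identifies $\cL^{\mathbf f}$ with the logarithm of the three-variable diagonal
class, that class is non-torsion.

Some condition on complex multiplication is needed. If $\mathbf g$ and
$\mathbf h$ have it by the same field, then the $L$-function is a product of two
factors, and both can have sign $-1$. We do not treat any case in which
$\mathbf g$ or $\mathbf h$ has complex multiplication, nor finite signs equal to
$-1$, nor the balanced $p$-adic $L$-function.

\section{Ichino's formula on thick sets}\label{sec:thick}

\subsection{The formula and the local integrals}\label{sec:local}

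We need the following consequence of Ichino's formula, due to Harris and Kudla.

\begin{thm}[\cite{HK}, \cite{Ich}]\label{thm:ichino}
For an admissible pair, $L(\pi_1,\pi_2)=0$ if and only if
$\int_{[G]}\varphi_1\varphi_2\bar\varphi_0=0$ for all $\varphi_i\in\pi_i$.
\end{thm}

At each place, $\Hom(\pi_{1,v}\otimes\pi_{2,v},\pi_{0,v})$ has dimension at most
one (\cite{Pra}, \cite{Lok}). Tempered matrix coefficients are bounded by
multiples of the Harish-Chandra function $\Xi$, and $\Xi^3$ is integrable. So
the local integral
\[ I_v(e_1,e_2,e_0)=\int_{\bG(\Q_v)}\ip{ge_1,e_1}\ip{ge_2,e_2}
\overline{\ip{ge_0,e_0}}\,dg \]
converges absolutely. At a finite place it is a positive constant times
$|\ip{t_v(e_1\otimes e_2),e_0}|^2$, where $t_v$ generates the space of
homomorphisms \cite[Theorem 6.4.1]{SV}. It is positive on spherical vectors
\cite[Lemma 2.2]{Ich}.

A \emph{family} $\cF\subset\cA_i$ is a non-empty subset defined by requiring,
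for each $q\mid N$, either that $\pi_q$ be a given discrete series
representation, or that it be a principal series $\pi(\chi_1,\chi_2)$ with given
restrictions $\chi_j|_{\Z_q^\times}$. The tempered representations $\tau$ of
$G(\Q_N)$ that satisfy these conditions and have the prescribed central
character are parametrized by a product $\cT$ of points and circles. Each
$\cA_i$ is a finite disjoint union of families. Admissibility is constant on a
product of two families.

\begin{thm}\label{thm:rect}
Let $\cF_1\times\cF_2$ be an admissible product of families, and let
$Y_i\subset\cF_i$ be thick. Then $L(\pi_1,\pi_2)\ne0$ for some
$(\pi_1,\pi_2)\in Y_1\times Y_2$.
\end{thm}

The proof occupies the rest of this section. We begin by choosing vectors.

At infinity, let $e_0,e_2$ be unit lowest weight vectors, and let $e_1$ be the
unit vector obtained by raising a lowest weight vector $m$ times. The tensor
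product of the holomorphic discrete series of weights $k_1$ and $k_2$ contains
that of weight $k$ once. The lowest weight vector of this summand gives the
$m$-th Rankin--Cohen bracket, and is not orthogonal to $e_1\otimes e_2$. Hence
$I_\infty(e_1,e_2,e_0)>0$ by Schur orthogonality.

Let $\Phi=\otimes\Phi_v\in\pi_0$ be a product of unit vectors, with
$\Phi_\infty=e_0$ and $\Phi_q$ spherical for $q\nmid N$. We take the Kirillov
function of $\Phi_p$ proportional to $|y|^{1/2}\mu_1(y)1_{\Z_p}(y)$, so that
\begin{equation}\label{eq:Phip}
\ip{u(x)\Phi_p,\Phi_p}=\int_{\Z_p}\psi(sx)\,ds\qquad(x\in\Q_p).
\end{equation}
Let $K_N\subset\prod_{q\mid N}G(\Z_q)$ be an open subgroup fixing $\Phi$. For
$g\in G(\R\times\Q_N)$ and $\tau\in\cT_i$ put
\[ \fm_0(g)=\ip{g\Phi,\Phi},\qquad
\fm_\tau(g)=\ip{g_\infty e_i,e_i}\sum_e\ip{g_Ne,e},\qquad
I(\tau_1,\tau_2)=\int_{\bG(\R\times\Q_N)}\fm_{\tau_1}\fm_{\tau_2}\bar\fm_0, \]
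where $e$ runs over an orthonormal basis of $\tau^{K_N}$. The function
$\fm_\tau(g)$ is continuous in $\tau$ and is $O(\Xi(g))$. So $I$ is continuous,
and it increases as $K_N$ shrinks. At any given point it is positive for small
$K_N$, because $t_q$ is surjective. By compactness we can fix $K_N$ such that
\begin{equation}\label{eq:Ipos}
\min_{\cT_1\times\cT_2}I>0.
\end{equation}
Put $K^p=K_N\prod_{q\nmid N}G(\Z_q)$.

\subsection{Reproducing kernels}

In this subsection we drop the index $i$. Let
$W_n=\bigoplus_{\pi\in Y}e_i\otimes(\pi^\infty)^{K^pK_n}$, where $\pi^\infty$ is
the finite part of $\pi$. Put $v_n=\vol(\bK_n)\asymp p^{-3n}$ and
\[ B_n(x,y)=v_n\sum_\varphi\varphi(y)\overline{\varphi(x)},\qquad
b_n(g)=\int_{[G]}B_n(x,xg)\,dx, \]
where $\varphi$ runs over an orthonormal basis of $W_n$. We lift elements of
$\bG$ to $G$ when necessary. None of our integrands will depend on the lifts.

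\begin{lem}\label{lem:bound}
There is a constant $C$ such that $|B_n(x,y)|\le C$ and
$\int_{[G]}|B_n(x,y)|^2dy\le Cv_n$. For every compact $D\subset\bG(\A^p)$ and
every $j\ge0$,
\begin{equation}\label{eq:L2}
\limsup_{n\to\infty}\frac1{v_n}\int_{D\times\bK_{n-j}}\int_{[G]}
|B_n(x,xg)|^2\,dx\,dg\le C.
\end{equation}
\end{lem}
\begin{proof}
Let $F$ be a cusp form of weight $w\ge2$ on $\Gamma(M)$ and write $z=x+iy$. Then
\[ y^w|F(z)|^2\ll\int_{\Gamma(M)\backslash\mathbb H}|F|^2y^{w-2}\,dx\,dy, \]
with a constant independent of $M$. To see this, move $z$ to the standard
fundamental domain of $\SL_2(\Z)$. If $y\le M$, the unit disc about $z$ maps to
$\Gamma(M)\backslash\mathbb H$ with bounded multiplicity, and the mean value
inequality applies. If $y>M$, apply the maximum principle to
$F(z)e^{-2\pi iz/M}$.

Adelically, this says that $|\varphi(x)|^2\ll v_n^{-1}\|\varphi\|^2$ for lowest
weight vectors of level $K^pK_n$. The same bound holds on $W_n$, since $e_i$ is
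obtained from a lowest weight vector by a fixed element of $C_c^\infty(G(\R))$.
Thus $B_n(x,x)\le C$. The first two assertions follow from Cauchy--Schwarz and
$\int|B_n(x,y)|^2dy=v_nB_n(x,x)$.

For $x$ in a compact subset of $\bG(\A)$, only finitely many $\gamma\in\bG(\Q)$
can satisfy $x^{-1}\gamma x\in DD^{-1}\times\bK_0$. If $\gamma\neq1$, the
$p$-component of $x^{-1}\gamma x$ stays away from $1$. So for any compact
$\cC\subset[G]$ and all large $n$,
\begin{equation}\label{eq:inj}
g\mapsto xg\ \text{ is injective on }D\times\bK_{n-j}\ \text{ for all }x\in\cC.
\end{equation}
The points $x\in\cC$ therefore contribute at most $C$ to \eqref{eq:L2}. The
others contribute $O_{D,j}(\vol([G]\setminus\cC))$, which can be made
arbitrarily small.
\end{proof}

The next lemma is a form of quantum ergodicity; compare \cite{AL} for regular
graphs.

\begin{lem}\label{lem:QE}
For every compact $\Omega\subset\bG(\A^p)$ and every $j\ge0$,
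\[ \lim_{n\to\infty}\frac1{v_n}\int_{\Omega\times\bK_{n-j}}\int_{[G]}
|B_n(x,xg)-b_n(g)|^2\,dx\,dg=0. \]
\end{lem}
\begin{proof}
We may assume $\Omega=\Omega_S\times\prod_{q\notin S}\bG(\Z_q)$, where the
finite set $S$ contains $\infty$ and the primes dividing $N$. We may also take
$g_q=1$ for $q\notin S$. Put $w_g(x)=B_n(x,xg)$, and let $R$ denote right
translation.

Fix $q\notin S$. Let $h$ and $h'$ run over the $q+1$ cosets in the
$G(\Z_q)$-double cosets of $a(q)$ and $a(q)^{-1}$ respectively. The two Hecke
operators are adjoint and preserve $W_n$, so
$\sum_{h'}B_n(xh',y)=\sum_hB_n(x,yh)$. Take $y=xa(q)^{-1}g$. One term on the
left is $w_g(xa(q)^{-1})$, and one term on the right is $w_g(x)$. As a function
of $x$, each of the other $2q$ terms has the same $L^2$-norm as $w_{g\delta_q}$,
where $\delta_q=\mathrm{diag}(q,q^{-1})\in G(\Q_q)$. Hence
\[ \|R(a(q)^{-1})w_g-w_g\|^2\le4q^2\|w_{g\delta_q}\|^2. \]
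The double coset of $\delta_q$ has volume $q(q+1)$, and its products with
$\Omega$ are disjoint for different $q$. For any finite set $\mathcal Q$ of
primes outside $S$, \eqref{eq:L2} therefore gives
\begin{equation}\label{eq:almostinv}
\limsup_n\frac1{v_n}\int_{\Omega\times\bK_{n-j}}\sum_{q\in\mathcal Q}
\|R(a(q)^{-1})w_g-w_g\|^2\,dg\le4C.
\end{equation}

Write $w_g=\sum_\eta c_\eta\,\eta\circ\det+w'$, where $\eta$ runs over the
finitely many characters with $\eta^2=1$ that are unramified outside
$S\cup\{p\}$, and $w'$ is orthogonal to all characters. For large $q$, the bound
of \cite{GJ} towards the Ramanujan conjecture gives
$|\ip{R(a(q)^{-1})w',w'}|\le\frac12\|w'\|^2$. Choose $\mathcal Q$ to consist of
large primes, with each $\eta\ne1$ equal to $-1$ on at least a quarter of them.
The sum in \eqref{eq:almostinv} is then at least
$|\mathcal Q|\cdot\|w_g-b_n(g)\|^2$. We conclude by letting
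$|\mathcal Q|\to\infty$.
\end{proof}

\subsection{The kernel attached to $f$}

Put $a=a(p)\in G(\Q_p)$ and
\[ F_n(x,y)=\int_{K_0}\Phi(y\kappa a^n)\overline{\Phi(x\kappa a^n)}\,d\kappa. \]
This kernel is bounded uniformly in $n$. To locate the set where it is not
small, we use measure classification in the following form.

\begin{thm}[\cite{Rat}, \cite{MT}, {\cite[Theorem 2]{Tom}}]\label{thm:ratner}
Let $\mathbf H$ be a connected semisimple $\Q$-group, and let $\Gamma$ be an
arithmetic lattice in $\mathbf H(\R\times\Q_p)$. Suppose that a probability
measure on $\Gamma\backslash\mathbf H(\R\times\Q_p)$ is invariant and ergodic
under a one-parameter unipotent subgroup $U$. Then it is the invariant measure
on a closed orbit $\Gamma P'h$. Here $P'$ has finite index in
$\mathbf P(\R\times\Q_p)$ for a connected $\Q$-subgroup $\mathbf P$, and
$U\subset h^{-1}P'h$.
\end{thm}

\begin{prop}\label{prop:tube}
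Let $\varepsilon>0$ and let $\cC\subset[G]$ be compact. There are a compact
$\Omega\subset\bG(\A^p)$ and $j\ge0$ such that, for all large $n$,
\[ |F_n(x,y)|\le\varepsilon\qquad\text{whenever }x,y\in\cC\text{ and }
y\notin x(\Omega\times\bK_{n-j}). \]
\end{prop}
\begin{proof}
We may assume that $\cC$ is $K_0$-stable. It then suffices to prove the same
statement with the average over $K_0$ replaced by the average over $u(\Z_p)$.
Suppose that this fails. Along a sequence $n\to\infty$ we obtain
$x_n,y_n\in\cC$ for which the average exceeds $\varepsilon$ in absolute value,
and such that
\begin{equation}\label{eq:far}
\text{for every $\Omega$ and $j$, we have }
y_n\notin x_n(\Omega\times\bK_{n-j})\text{ for large }n.
\end{equation}
Lift the points to $X=G(\Q)\R_{>0}\backslash G(\A)$, which is proper over $[G]$.
Let $\mu_n$ be the distribution of $(x_nu(t)a^n,y_nu(t)a^n)$ for $t$ uniform in
$\Z_p$.

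Expanding horocycles equidistribute in the $\SL_2(\A)$-orbits of $X$, uniformly
for base points in a compact set. Indeed, the horocycle averages of a test
function with mean zero on each orbit are equicontinuous, and they tend weakly
to zero by the Howe--Moore theorem. So a subsequence of $\mu_n$ converges to a
probability measure $\mu$ whose marginals are the invariant measures on two
$\SL_2(\A)$-orbits. The measure $\mu_n$ is invariant under the diagonal action
of $u(p^{-n}\Z_p)$, so $\mu$ is invariant under that of $U=u(\Q_p)$.

Modulo $K^p$, each of the two orbits is a quotient of $H=\SL_2(\R\times\Q_p)$ by
an irreducible arithmetic lattice, and $U$ acts ergodically on it. Almost every
ergodic component of $\mu$ therefore has the same marginals as $\mu$. Apply
Theorem \ref{thm:ratner} to such a component. The group
$\mathbf P\subset\SL_2\times\SL_2$ surjects onto both factors, so it is either
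the whole product or the graph of conjugation by an element of $G(\Q)$. Also,
$H$ has no proper subgroup of finite index.

In the first case the component is the product measure, and
$\overline{\Phi(x)}\Phi(y)$ has integral zero because $\Phi$ is cuspidal. In the
second case it is carried by a set $\{(x_0h,x_0hg):h\in H\}$ with $g\in G(\A)$.
Its stabilizer $\{(h,g^{-1}hg)\}$ contains the diagonal copy of $U$, so $g_p$
centralizes $U$. Since $\overline{\Phi(x)}\Phi(y)$ has non-zero integral against
$\mu$, the image of $\mu$ in $[G]^2$ gives positive mass to
\[ \cG=\{(x,xg):x\in[G],\ g\in\bG(\A^p)\times U\}. \]

We contradict this by the linearization method of Dani and Margulis \cite{DM}.
Call $x$ \emph{singular} if some non-trivial element of $x^{-1}\bG(\Q)x$ has its
$p$-component in $U$. The $p$-component of a singular point lies in a countable
union of cosets of the Borel subgroup, so these points form a null set for the
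first marginal. Hence there are a compact set $\cC_1$ of non-singular points, a
relatively compact open $\Omega\subset\bG(\A^p)$ and $\ell\ge0$ such that
$\mu(\cG_1)>0$, where
\[ \cG_1=\{(x,xg):x\in\cC_1,\ g\in\Omega\times u(p^{-\ell}\Z_p)\}. \]

An element of $\bG(\Q_p)$ with non-zero trace is uniquely represented by $1+Z$
with $Z=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&-\alpha\end{smallmatrix}\right)$.
Fix $e\ge1$. For $s>\ell+2e$ put
\[ \|Z\|=\max(p^s|\alpha|,\,p^{-\ell}|\beta|,\,p^s|\gamma|),\qquad
V=\{1+Z:\|Z\|\le1\},\qquad V'=\{1+Z:\|Z\|\le p^e\}. \]
The sets $V$ and $V'$ are compact and open, and $V'$ shrinks to
$u(p^{-\ell-e}\Z_p)$ as $s\to\infty$. Since $\bG(\Q)$ is discrete and $\cC_1$ is
compact and non-singular, we can choose $s$ and an open $\cC_2\supset\cC_1$ such
that
\begin{equation}\label{eq:inj2}
g\mapsto xg\ \text{ is injective on }\Omega\times V'\ \text{ for all }x\in\cC_2.
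\end{equation}
The set $\cG_2=\{(x,xg):x\in\cC_2,\ g\in\Omega\times V\}$ is open and contains
$\cG_1$.

Suppose that $(x_nu(t_0)a^n,y_nu(t_0)a^n)\in\cG_2$. Then $y_n=x_ng$ in $[G]$,
with $g^p\in\Omega$ and $g_p=1+Z_0$, where
\[ Z(t)=a^{-n}u(-t)Z_0u(t)a^n \]
satisfies $\|Z(t_0)\|\le1$. The entries of $Z(t)$ are polynomials of degree at
most $2$ in $t$. Its upper right entry is
$p^{-n}(\beta_0+2\alpha_0t-\gamma_0t^2)$. Let $J\subset\Z_p$ be the largest ball
containing $t_0$ on which $\|Z(t)\|\le p^e$.

If $J=\Z_p$, then evaluation at $t=0,\pm1$ gives $g_p\in\bK_{n-\ell-e}$. This is
excluded for large $n$ by \eqref{eq:far}. So $\|Z(t)\|>p^e$ somewhere on the
next larger ball. By Lagrange interpolation, the proportion of $t\in J$ with
$\|Z(t)\|\le1$ is then $O(p^{-e/2})$, with a constant depending only on $p$.

The balls belonging to different pairs $(g,J)$ are disjoint. For suppose that
$J\subset J'$. Then \eqref{eq:inj2}, applied to $x_nu(t_0)a^n$, gives $g=g'$,
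and maximality gives $J=J'$. It follows that $\mu_n(\cG_2)=O(p^{-e/2})$ for
large $n$. As $\cG_2$ is open, $\mu(\cG_1)=O(p^{-e/2})$. Letting $e\to\infty$
gives the contradiction.
\end{proof}

\subsection{Passing to the limit}

Assume now that $L(\pi_1,\pi_2)=0$ on $Y_1\times Y_2$. Expanding the kernels and
applying Theorem \ref{thm:ichino} gives
\begin{equation}\label{eq:zero}
\frac1{v_n}\int_{[G]^2}B_{1,n}(x,y)B_{2,n}(x,y)\overline{F_n(x,y)}\,dx\,dy=0.
\end{equation}
Given $\varepsilon>0$, take a compact $\cC$ with
$\vol([G]\setminus\cC)\le\varepsilon$. Let $\Omega$ and $j$ be at least as large
as in Proposition \ref{prop:tube}. The implied constants below do not depend on
$\varepsilon$, $\Omega$ or $j$.

By Lemma \ref{lem:bound} and Cauchy--Schwarz, the pairs with $x\notin\cC$ or
$y\notin\cC$ contribute $O(\varepsilon)$ to \eqref{eq:zero}, even in absolute
value. So do the pairs in $\cC^2$ with $y\notin x(\Omega\times\bK_{n-j})$. By
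\eqref{eq:inj}, we are left with an integral over $x\in\cC$ and
$g\in\Omega\times\bK_{n-j}$, with $y=xg$. In it we replace $B_{i,n}(x,xg)$ by
$b_{i,n}(g)$, at a cost of $o(1)$ by Lemma \ref{lem:QE}. We then extend the
integral to all $x$, at a cost of $O(\varepsilon)$ by \eqref{eq:L2}. Thus
\begin{equation}\label{eq:small}
\limsup_n\Big|\frac1{v_n}\int_{\Omega\times\bK_{n-j}}
b_{1,n}b_{2,n}\overline{\Psi}_n\,dg\Big|=O(\varepsilon),\qquad
\Psi_n(g)=\int_{K_0}\ip{a^{-n}\kappa^{-1}g\kappa a^n\Phi,\Phi}\,d\kappa.
\end{equation}

We describe the limits of these functions spectrally. At $p$ this is a simple
case of the orbit method (compare \cite{NV}). Let $\fg$ be the space of trace
zero matrices. For large $n$, the map $Z\mapsto1+p^nZ$ identifies
$p^{-j}\fg(\Z_p)/\fg(\Z_p)$ with $\bK_{n-j}/\bK_n$. The space $\pi_p^{K_n}$ is a
sum of characters $1+p^nZ\mapsto\psi(\tr\xi Z)$ of the group of
$Z\in p^{-\lfloor n/2\rfloor}\fg(\Z_p)$. Here $\xi\in\fg(\Z_p)$ is determined
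modulo $p^{\lfloor n/2\rfloor}$. Spreading each multiplicity uniformly over its
residue class gives a measure $\lambda_{\pi,n}$ on $\fg(\Z_p)$, invariant under
conjugation by $K_0$. Call $\xi$ \emph{primitive} if $\xi\not\equiv0\bmod p$.
For large $n$, the primitive elements have mass $d_n(\pi)-d_{n-1}(\pi)$.

At each $q\nmid N$, choose unramified square roots of the three central
characters, compatibly with $\omega_0=\omega_1\omega_2$, and twist by their
inverses. This does not change the integrand of \eqref{eq:small}. Each $\pi_q$
is then determined by its normalized Hecke eigenvalue $\theta_q\in[-2,2]$. Let
$\sigma_{\theta_q}$ be its spherical function, with $\sigma_{\theta_q}(1)=1$.
Put
\[ \Theta=\fg(\Z_p)\times\prod_{q\nmid N}[-2,2],\qquad
\cZ=\fg(\Q_p)/\fg(\Z_p)\times\bG(\A^{Np\infty}),\qquad
E_\theta(z)=\psi(\tr\xi Z)\prod_{q\nmid N}\sigma_{\theta_q}(g_q), \]
for $\theta=(\xi,(\theta_q))$ and $z=(Z,(g_q))$. Give $\Theta$ the product $P$
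of the Haar probability measure and the spherical Plancherel measures $P_q$.
Then $\phi\mapsto\check\phi=\int\phi(\theta)E_\theta\,dP$ is an isometry from
$L^2(P)$ onto the spherical functions in $L^2(\cZ)$.

In these coordinates, for $g\in G(\R\times\Q_N)$,
\[ b_{i,n}(g,z)=\int_{\cT_i\times\Theta}\fm_\tau(g)E_\theta(z)\,d\lambda_{i,n},
\qquad\lambda_{i,n}=v_n\sum_{\pi\in Y_i}\delta_{\tau(\pi)}\otimes
\lambda_{\pi,n}\otimes\delta_{(\theta_q(\pi))}. \]
The mass of $\lambda_{i,n}$ is at most $b_{i,n}(1)\le C$. Pass to a subsequence
along which $\lambda_{i,n}\to\lambda_i$ weakly for $i=1,2$. Then $b_{i,n}$
converges pointwise and boundedly to the corresponding integral $b_i$ against
$\lambda_i$. By \eqref{eq:L2} and Fatou's lemma, $b_i$ is square-integrable.
Since $Y_i$ is thick, $\lambda_i$ gives positive mass to the open and closed set
where $\xi$ is primitive.

Put $\mathbf n=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. As
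$n\to\infty$, the matrix $a^{-n}(1+p^nZ)a^n$ tends to $u(\tr\mathbf nZ)$. Let
$\rho$ be the distribution of $s\kappa\mathbf n\kappa^{-1}$ for uniform
$s\in\Z_p$ and $\kappa\in K_0$. By \eqref{eq:Phip}, for bounded $Z$ and large $n$
we have
\[ \Psi_n(g,z)=\fm_0(g)\Psi(z),\qquad
\Psi(z)=\int\psi(\tr\eta Z)\,d\rho(\eta)\prod_{q\nmid N}\sigma_{\theta_q(\pi_0)}(g_q). \]
In \eqref{eq:small}, let $n\to\infty$, then exhaust the group, and then let
$\varepsilon\to0$. We obtain
\begin{equation}\label{eq:limit}
\int_{\bG(\R\times\Q_N)}\int_{\cZ}b_1(g,z)\,b_2(g,z)\,
\overline{\fm_0(g)\Psi(z)}\,dz\,dg=0.
\end{equation}

\subsection{Positivity}

\begin{lem}\label{lem:coupling}
There is a probability measure $\nu$ on $\Theta\times\Theta$, with both
marginals equal to $P$, such that
\[ \int_{\cZ}\check\phi_1\check\phi_2\overline\Psi\,dz
=\int\phi_1(\theta)\phi_2(\theta')\,d\nu\qquad(\phi_1,\phi_2\in L^2(P)). \]
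Moreover $\nu(A_1\times A_2)>0$ whenever the $A_i\subset\Theta$ are
$K_0$-invariant Borel sets of positive measure on which $\xi$ is primitive.
\end{lem}
\begin{proof}
Let $\nu_p$ be the distribution of $(\xi,\eta-\xi)$, where $\xi$ is uniform and
$\eta$ is independent of it with distribution $\rho$. For $q\nmid N$ let
$\nu_q=I_q(\theta_q,\theta_q')\,dP_q\,dP_q$, where $I_q>0$ is the local integral
on unit spherical vectors. The local version of the identity holds at $p$ by
Fourier inversion, and at $q$ by Fubini's theorem. Taking one of the two
functions to be $1$ shows that $\nu_q$ has marginals $P_q$. Put
$\nu=\nu_p\otimes\bigotimes\nu_q$. The identity holds for products of a locally
constant function of $\xi$ and a polynomial in the $\theta_q$. Both sides are
bounded bilinear forms on $L^2(P)$, so it holds in general.

A primitive $\xi$ is $K_0$-conjugate to its companion matrix, and
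$\det:\fg(\Z_p)\to\Z_p$ is a submersion at $\xi$. So $A_i$ is the inverse image,
within the primitive part, of a set $A_i'\subset\Z_p\times\prod[-2,2]$ of
positive measure. To compute the distribution of the two determinants we may
conjugate $\eta$ to $s\mathbf n$. For
$\xi=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&-\alpha\end{smallmatrix}\right)$
we have
\[ \det\xi=-\alpha^2-\beta\gamma,\qquad\det(s\mathbf n-\xi)=\det\xi+\beta s. \]
If $\beta$ is a unit, then both matrices are primitive, and the two determinants
are uniform and independent as $(\gamma,s)$ varies. Therefore
$\nu(A_1\times A_2)\ge(1-p^{-1})\nu'(A_1'\times A_2')$, where $\nu'$ is the
product of Haar measure on $\Z_p^2$ and the $\nu_q$.

Split the coordinates into a finite head, which includes $p$, and a tail. By
Lebesgue density in product spaces (martingale convergence), the head can be
taken so large that, for $i=1,2$, the tail fibre of $A_i'$ has measure greater
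than $1/2$ over a set $A_i''$ of heads of positive measure. The head part of
$\nu'$ has a positive density, so it gives positive mass to $A_1''\times A_2''$.
The tail part has the right marginals, so it gives positive mass to any product
of two sets of measure greater than $1/2$. Hence $\nu'(A_1'\times A_2')>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
For $g_N\in K_N$ we have $b_i(g,z)=\ip{g_\infty e_i,e_i}\,b_i(1,z)$, so
$b_i(1,\cdot)\in L^2(\cZ)$. This function is the transform of the projection of
$\fm_\tau(1)\lambda_i$ to $\Theta$. The functions $\theta\mapsto E_\theta(z)$
span a dense subspace of $C(\Theta)$, so that projection has an $L^2$ density
with respect to $P$. As $\fm_\tau(1)\ge1$, we can disintegrate
\[ \lambda_i=\int\lambda_{i,\theta}\,dP(\theta), \]
where $\lambda_{i,\theta}$ is a measure on $\cT_i$ whose mass $\phi_i(\theta)$
lies in $L^2(P)$. The function $\phi_i$ may be taken $K_0$-invariant. It is
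positive on a set of positive measure on which $\xi$ is primitive.

For fixed $g$, the function $b_i(g,\cdot)$ is the transform of
$\theta\mapsto\int\fm_\tau(g)\,d\lambda_{i,\theta}(\tau)$, which is
$O(\Xi(g)\phi_i(\theta))$. By Lemma \ref{lem:coupling} and Fubini's theorem, the
left side of \eqref{eq:limit} equals
\[ \int_{\Theta^2}\int_{\cT_1\times\cT_2}I(\tau_1,\tau_2)\,
d\lambda_{1,\theta}\,d\lambda_{2,\theta'}\,d\nu
\ \ge\ (\min I)\int\phi_1(\theta)\phi_2(\theta')\,d\nu. \]
This is positive by \eqref{eq:Ipos} and the last assertion of the lemma, which
contradicts \eqref{eq:limit}.
\end{proof}

\section{Zero sets in the big Hecke algebra}\label{sec:zero}

Fix a family $\cF$ of weight $w$ and central character $\omega$. For a positive
integer $c$ prime to $Np$, let $a_c(\pi)$ be the $c$-th coefficient of the
newform in $\pi$. Let $E/\Q_p$ be a finite extension, with ring of integers
$\cO$, such that $E$ contains the values of $\omega$ and $\cF$ is stable under
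$\mathrm{Gal}(\Qb/E)$.

Let $\T_n$ be the $\cO$-span of the functions $a_c$ on the finite set $\cF(n)$.
It is an $\cO$-algebra. By Galois stability and strong multiplicity one,
$\T_n\otimes_\cO\Qb$ is the algebra of all functions on $\cF(n)$. Put
$\T=\varprojlim\T_n$, viewed as a ring of functions on $\cF$. A \emph{zero set}
is the set $V(I)\subset\cF$ of common zeros of an ideal $I\subset\T$, for some
choice of $E$. Enlarging $E$ simply extends scalars in everything below.

\subsection{Growth of coinvariants}

Fix $r\ge1$ such that $\omega_0,\omega_1,\omega_2$ are trivial on $1+p^r\Z_p$.
Put $\sK_n=K_n\cap\SL_2(\Z_p)$ and $\Lambda=\cO[[\sK_r]]$. The group $\sK_r$ is
uniform, so $\Lambda$ and $\Lambda\widehat\otimes\Lambda$ are Noetherian
domains. The first part of the next lemma is Harris's theorem \cite{Har}.

\begin{lem}\label{lem:harris}
If $M$ is a finitely generated $\Lambda$-module of rank $\delta$, then
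$\rank_\cO M_{\sK_n}=\delta p^{3(n-r)}+O(p^{2n})$. If $M$ is a finitely
generated $\Lambda\widehat\otimes\Lambda$-module of rank $\delta$, then
\[ \rank_\cO M_{\sK_n\times\sK_{n'}}=p^{3(n+n'-2r)}
\big(\delta+O(p^{-n}+p^{-n'})\big). \]
\end{lem}
\begin{proof}
There are maps in both directions between $M$ and a free module of rank
$\delta$, with torsion cokernels. Coinvariants are right exact, so it suffices
to treat a cyclic module defined by one non-zero relation $x$. We may assume
that $x$ is non-zero modulo a uniformizer. The reduction of the Iwasawa algebra
has as its graded ring a polynomial ring in three or six variables
\cite[Theorem 7.24]{DDMS}. Taking $\sK_n$-coinvariants kills the $p^{n-r}$-th
powers of the corresponding three variables. The rank is therefore at most the
number of remaining monomials that are not divisible by the leading monomial of
the symbol of $x$. This gives the error terms.
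\end{proof}

\subsection{The completed homology of a family}

We will use the following observation twice. Let $A\to B$ be a map of modules
over an algebra, with $B$ semisimple, and let $\mathfrak J$ be any set of
elements of the algebra. Then the kernel and cokernel of
$A/\mathfrak JA\to B/\mathfrak JB$ have dimensions at most those for $A\to B$.
This holds because the image of $A$ is a direct summand of $B$.

\begin{prop}\label{prop:M}
There are a finitely generated $\Lambda$-module $M$ with a commuting continuous
action of $\T$, bounded integers $e(\pi)\ge1$, and $\T$-linear maps
\[ M_{\sK_n}\otimes\Qb\longrightarrow\bigoplus_{\pi\in\cF(n)}\Qb^{\,e(\pi)d_n(\pi)}
\qquad(n\ge r) \]
whose kernels and cokernels have dimension $O(p^{2n})$. Here $\T$ acts on the
summand indexed by $\pi$ through evaluation at $\pi$.
\end{prop}
\begin{proof}
For a small enough $K_N$, there is a set $\mathfrak J$ in the Hecke algebra of
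$K_N$ with the following property. An irreducible generic representation $\tau$
of $G(\Q_N)$ satisfies the local conditions defining $\cF$ if and only if
$\tau^{K_N}/\mathfrak J\tau^{K_N}\ne0$. For a discrete series condition we use
the annihilator of the invariants of that representation. For a principal series
condition we use $1-e_\sigma$, where $e_\sigma$ is the idempotent of the
$G(\Z_q)$-type that detects those principal series \cite{Hen}. We work in the
normalization in which Hecke eigenvalues are algebraic. After enlarging $E$ and
rescaling, we may assume that $\mathfrak J$ has coefficients in $\cO$.

Let $X_n$ be the open modular curve of level $K^p\sK_n(1+p^r\Z_p)$, where the
last factor is central. Let $\mathsf V$ be the local system
$\mathrm{Sym}^{w-2}\cO^2$. The curve $X_r$ is homotopy equivalent to a finite
graph. The cover $X_n\to X_r$ has group $\sK_r/\sK_n$, and it is connected over
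each component by strong approximation. Put
$\widetilde M=\varprojlim H_1(X_n,\mathsf V)$. Cellular chains give an exact
sequence
\[ 0\to\widetilde M\to\Lambda^{c_1}\to\Lambda^{c_0}\to Q\to0, \]
in which $Q=\varprojlim H_0(X_n,\mathsf V)$ is finitely generated over $\cO$. So
$\widetilde M$ is finitely generated. The map
$\widetilde M_{\sK_n}\to H_1(X_n,\mathsf V)$ has kernel $H_2(\sK_n,Q)$ and
cokernel $H_1(\sK_n,Q)$. These have bounded rank, since $\sK_n$ is uniform of
dimension three.

By Poincar\'e duality, $H_1(X_n,\mathsf V)\otimes\Qb$ surjects onto the cuspidal
cohomology. The kernel has dimension $O(p^{2n})$, which is the order of the
number of cusps. By Eichler--Shimura, the cuspidal cohomology is a semisimple
Hecke module, containing two copies of the invariants of each cuspidal
representation of weight $w$.

Let $\widetilde\T$ be the inverse limit over $n$ of the image of the spherical
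Hecke algebra away from $Np$ in
$\prod_{r\le n'\le n}\mathrm{End}\,H_1(X_{n'},\mathsf V)$. It acts on
$\widetilde M$, and by compactness it surjects onto $\T$. Let $\mathfrak a$ be
the kernel, and put
$M=\widetilde M/(\mathfrak a\widetilde M+\mathfrak J\widetilde M)$. A
representation killed by $\mathfrak a$ has central character $\omega$. So the
representations that survive in the corresponding quotient of cuspidal
cohomology are exactly those of $\cF(n)$. The observation above gives the
result, with $e(\pi)=2\dim\pi_N^{K_N}/\mathfrak J\pi_N^{K_N}$.
\end{proof}

\subsection{Thin and thick zero sets}

Combining Proposition \ref{prop:M}, the same observation and Lemma
\ref{lem:harris}, we find
\begin{equation}\label{eq:count}
\sum_{\pi\in V(I)}e(\pi)d_n(\pi)=\delta p^{3(n-r)}+O(p^{2n}),
\qquad\delta=\rank_\Lambda M/IM.
\end{equation}
The integer $\delta$ thus depends only on the set $V=V(I)$, and we write it as
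$\delta(V)$. If $\delta(V)=0$, then $V$ is thin by \eqref{eq:dn}. If
$\delta(V)>0$, then $V$ is thick, as we see by subtracting the formulas for $n$
and $n-1$.

\begin{prop}\label{prop:dichotomy}
There are finitely many thick sets $Y^1,\dots,Y^s\subset\cF$ such that every
intersection of zero sets either is thin or contains one of the $Y^i$.
\end{prop}
\begin{proof}
Call a zero set $V$ \emph{minimal} if $\delta(V)>0$ and every zero set contained
in $V$ has $\delta$ equal to $0$ or $\delta(V)$. Every thick zero set contains a
minimal one, since $\delta$ is an integer. Choose a maximal collection
$V(I_1),\dots,V(I_s)$ of minimal sets with thin pairwise intersections. It is
finite, because \eqref{eq:count} gives $s\le\delta(\cF)$. Let $M_i$ be the
maximal $\Lambda$-torsion-free quotient of $M/I_iM$, and put
$Y^i=V(\mathrm{Ann}_\T M_i)$. The module $M/(\mathrm{Ann}_\T M_i)M$ surjects
onto $M_i$, so $Y^i$ is thick.

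Let $V(J)$ be thick. It contains a minimal set, so by maximality of the
collection $\delta(V(J)\cap V(I_i))>0$ for some $i$. By minimality,
$M/(I_i+J)M$ and $M/I_iM$ then have the same rank. Hence $J(M/I_iM)$ is torsion.
So $J$ kills $M_i$, and $V(J)\supset Y^i$.

Finally, consider an arbitrary intersection of zero sets that is not thin. Every
finite subintersection is a thick zero set, and so contains some $Y^i$. As there
are only finitely many $i$, a single $Y^i$ lies in all of them.
\end{proof}

For two families, let $V\subset\cF_1\times\cF_2$ be the set of common zeros of
an ideal of $\T_1\widehat\otimes\T_2$. Applying the same reasoning to
$M_1\widehat\otimes M_2$ gives an integer $\delta\ge0$ such that
\begin{equation}\label{eq:count2}
\sum_{(\pi_1,\pi_2)\in V}e(\pi_1)e(\pi_2)d_n(\pi_1)d_{n'}(\pi_2)
=p^{3(n+n'-2r)}\big(\delta+O(p^{-n}+p^{-n'})\big).
\end{equation}

\section{$p$-adic Petersson inner products}\label{sec:pet}

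\subsection{Fourier coefficients and brackets}

Let $\cS_w$ be the space of holomorphic cusp forms of weight $w$ and all levels.
We view them as functions on $G(\A^\infty)\times\mathbb H$ satisfying
$F(\gamma g,\gamma z)=j(\gamma,z)^wF(g,z)$ for $\gamma\in G(\Q)^+$, where
$j(\gamma,z)$ is the usual factor $cz+d$. Then
$\cS_w=\bigoplus\pi^\infty\otimes|\det|^{-w/2}$, and
\[ F(a(y),z)=\sum_{\nu\in\Q_{>0}}c_F(\nu y)e^{2\pi i\nu z}, \]
where $c_F$ is $|y|^{-w/2}$ times the Kirillov function of $F$. The norm
$\|F\|=\sup_y|c_F(y)|_p$ is finite, as modular forms have bounded denominators.
We say that $F$ is defined over $E$, or over $\cO$, if $c_F$ takes values there.

The $m$-th Rankin--Cohen bracket maps $\cS_{k_1}\otimes\cS_{k_2}$ to $\cS_k$,
equivariantly for the unitary normalizations. It is given by
\begin{equation}\label{eq:bracket}
c_{[F_1,F_2]}(y)=\sum_{\nu_1+\nu_2=1}
Q_m(|\nu_1y|^{-1},|\nu_2y|^{-1})\,c_{F_1}(\nu_1y)\,c_{F_2}(\nu_2y),
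\end{equation}
where $Q_m$ is a polynomial with integer coefficients. Composing it with the
orthogonal projection $\mathrm{pr}$ onto $\pi_0^\infty$ gives an equivariant map
$t:\pi_1^\infty\otimes\pi_2^\infty\to\pi_0^\infty$. By the description of the
archimedean trilinear form in Section \ref{sec:local} and by Theorem
\ref{thm:ichino}, an admissible pair satisfies
\begin{equation}\label{eq:t}
L(\pi_1,\pi_2)=0\iff t=0.
\end{equation}
The canonical models of modular curves give an action of $\Aut(\C)$ on $\cS_w$
that commutes with $G(\A^\infty)$ and with brackets. Admissibility is also
preserved by conjugation. So $\cV$ is stable under the automorphisms that fix
the coefficients of $f$ and the values of $\omega_1$ and $\omega_2$.

\subsection{The linear functional and its interpolation}

Near $0$, a Kirillov function of $\pi_{0,p}$ has the form
$|y|^{1/2}(A\mu_1(y)+B\mu_2(y))$. Let $\lambda_p$ be the functional that
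extracts $A$. It is invariant under $u(\Q_p)$, and $a(y)$ acts on it by
$|y|^{1/2}\mu_1(y)$. Given any linear functional $\lambda^p$ on the part of
$\pi_0$ away from $p\infty$, put
$\lambda=(\lambda^p\otimes\lambda_p)\circ\mathrm{pr}$ on $\cS_k$.

For $\pi\in\cA_i$, let $F_\pi$ be the newform with its coefficients at indices
not prime to $Np$ removed. Its Kirillov function at each prime dividing $Np$ is
the characteristic function of the units. Let $h_1,h_2\in G(\Q_N)$ have bottom
row $(0,1)$, and define a function on $\cF_1\times\cF_2$ by
\begin{equation}\label{eq:L}
\cL(\pi_1,\pi_2)=\lambda\big([h_1F_{\pi_1},h_2F_{\pi_2}]\big).
\end{equation}

\begin{prop}\label{prop:interp}
For $E$ large enough, $\cL\in(\T_1\widehat\otimes\T_2)[1/p]$.
\end{prop}
\begin{proof}
Let $D_{i,n}$ be the module of forms defined over $\cO$ in the span of the
$F_\pi$ with $\pi\in\cF_i(n)$. Taking Fourier coefficients identifies it with
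$\Hom_\cO(\T_{i,n},\cO)$. Let $F_i\in D_{i,n}$ and put $F=[h_1F_1,h_2F_2]$.

Translation by $h_i$ shifts the argument of $c_{F_i}$ and multiplies its values
by roots of unity of bounded order. The rational number $|y|^{-1}$ is a $p$-adic
unit on the support of $c_{h_iF_i}$. So by \eqref{eq:bracket}, $F$ is defined
over $\cO$ once $E$ is large, independently of $n$.

The level of $F$ away from $p$ is bounded independently of $n$. At $p$, the form
$F$ is fixed by $u(\Z_p)$ and $a(\Z_p^\times)$, and it has central character
$\omega_0$. It therefore has level $\Gamma_0(p^j)$ with that character for some
$j\ge r$. The operator $U_p=p^{-1}\sum_{x\bmod p}u(x)a(p)$ replaces $c_F(y)$ by
$c_F(yp)1_{\Z_p}(y_p)$, where $p$ is viewed in $\Q_p^\times$. So it preserves
forms over $\cO$. It lowers the level from $p^j$ to $p^{j-1}$ when $j>r$, and it
satisfies $\lambda\circ U_p=\alpha_f\lambda$. Thus
\[ \lambda(F)=\alpha_f^{\,r-j}\lambda(U_p^{j-r}F), \]
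where $U_p^{j-r}F$ is a form over $\cO$ in a fixed finite-dimensional space.

For large $E$, that space has a basis defined over $E$ on which $\lambda$ takes
values in $E$. As $\alpha_f$ is a unit, we get $\lambda(F)\in p^{-c}\cO$ with
$c$ independent of $n$. By duality, the restriction of $p^c\cL$ to
$\cF_1(n)\times\cF_2(n)$ lies in $\T_{1,n}\otimes\T_{2,n}$. Now take the inverse
limit.
\end{proof}

\subsection{The local factors}

\begin{prop}\label{prop:detect}
For an admissible pair, $L(\pi_1,\pi_2)=0$ if and only if all the functions
\eqref{eq:L} vanish at $(\pi_1,\pi_2)$.
\end{prop}
\begin{proof}
One direction is immediate from \eqref{eq:t}. For the other, suppose $t\ne0$. By
local uniqueness $t=\otimes t_v$, and $t_q$ is non-zero on spherical vectors for
$q\nmid N$. It remains to consider the primes dividing $Np$. At such a prime
$v$, let $S_i=C_c^\infty(\Q_v^\times)$, viewed inside the Kirillov model of
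$\pi_{i,v}$.

Let $q\mid N$. The translates of $1_{\Z_q^\times}$ by matrices with bottom row
$(0,1)$ span $S_i$. So we must show that $t_q(S_1\otimes S_2)\ne0$. If
$\mathbf w$ is the Weyl element, then $S_i$ has finite codimension and
$\pi_{i,q}=S_i+\mathbf wS_i$ \cite[\S2]{JL}. Choose a non-zero
$e\in S_1\cap\mathbf wS_1$. If $t_q(S_1\otimes S_2)=0$, then $t_q(e\otimes\cdot)$
kills both $S_2$ and $\mathbf wS_2$, and so is zero. The irreducibility of
$\pi_{1,q}$ then gives $t_q=0$, a contradiction.

At $p$, the functional $\lambda_p\circ t_p$ is non-zero, because $t_p$ is
surjective. Its restriction to $S_1\otimes S_2$ is invariant under $u(\Q_p)$ and
is an eigenvector for the elements $a(y)$. It therefore has the form
\[ \phi_1\otimes\phi_2\longmapsto
c\int_{\Q_p^\times}\phi_1(y)\phi_2(-y)|y|^{-1/2}\mu_1(y)^{-1}\,d^\times y. \]
Since $\mu_1$ is unramified, this is non-zero on
$1_{\Z_p^\times}\otimes1_{\Z_p^\times}$ provided $c\ne0$.

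Suppose $c=0$. The spaces $S_i$ have no $u(\Q_p)$-coinvariants, so
$\lambda_p\circ t_p$ factors through the tensor product of the Jacquet modules
$\pi_{i,p}/S_i$. By temperedness, the characters of $a(y)$ on each of these have
absolute value $|y|^{1/2}$ or $|y|$. No product of two such characters equals
$|y|^{1/2}\mu_1(y)$, so $c\neq0$.
\end{proof}

\section{Proving the non-vanishing theorems}\label{sec:proofs}

\subsection{Almost all pairs}

\begin{proof}[Proof of Theorem \ref{thm:A}]
It suffices to treat one admissible product of families $\cF_1\times\cF_2$. Let
$Y_1^i\subset\cF_1$ and $Y_2^j\subset\cF_2$ be the thick sets of Proposition
\ref{prop:dichotomy}. By Theorem \ref{thm:rect} and Proposition
\ref{prop:detect}, for each $(i,j)$ some function $\cL_{ij}$ of the form
\eqref{eq:L} is not identically zero on $Y_1^i\times Y_2^j$. Let $V$ be the set
of common zeros of these finitely many functions. It contains
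$\cV\cap(\cF_1\times\cF_2)$, and it contains none of the products
$Y_1^i\times Y_2^j$. By Proposition \ref{prop:interp}, it is defined by an ideal
of $\T_1\widehat\otimes\T_2$. In particular, its slices in either direction are
zero sets.

For each $i$, the set $\{\pi_2:Y_1^i\times\{\pi_2\}\subset V\}$ is an
intersection of zero sets that contains no $Y_2^j$. So it is thin. Let
$\mathcal E$ be the union of these sets over $i$. If $\pi_2\notin\mathcal E$,
then the slice of $V$ at $\pi_2$ contains no $Y_1^i$, and so is thin. This
proves (2).

Now apply \eqref{eq:count2} to $V$. The terms with $\pi_2\in\mathcal E$
contribute $O(p^{3n+2n'})$, and the others contribute $O_{n'}(p^{2n})$. Letting
$n\to\infty$ gives $\delta=O(p^{-n'})$, so $\delta=0$. For $n=n'$ the sum is
therefore $O(p^{5n})$. By \eqref{eq:dn}, each non-zero term is $\gg p^{2n}$.
This proves (1).
\end{proof}

\subsection{Hida families}

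The last ingredient is the following theorem.

\begin{thm}[Hida, \cite{Hi11}, \cite{Hi14}]\label{thm:hida}
Let $\mathbf g$ be a primitive cuspidal Hida family without complex
multiplication. On every infinite set of specializations $g$ of a fixed weight
at least $2$, the degree of the Hecke field $\Q(\mu_{p^\infty})(g)$ over
$\Q(\mu_{p^\infty})$ is unbounded.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Write $\omega_g=\omega_g'\chi_g^2$, where $\chi_g$ has $p$-power order and
$p$-power conductor, and $\omega_g'$ depends only on $\mathbf g$ and $k_1$. Do
the same for $h$. Then $\vartheta=\vartheta'\chi_g\chi_h$, where
$\vartheta'^2=\omega_f\omega_g'\omega_h'$. There are at most two choices of
$\vartheta'$, so we may fix one. Put
\[ \pi_1(g)=\pi_g\otimes\chi_g^{-1}\omega_f\vartheta'^{-1},\qquad
\pi_2(h)=\pi_h\otimes\chi_h^{-1}. \]
These have the fixed central characters $\omega_1=\omega_f\omega_h'^{-1}$ and
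$\omega_2=\omega_h'$. They lie in $\cA_1$ and $\cA_2$ for a suitable $N$, and
the $L$-value in the theorem is $L(\pi_1(g),\pi_2(h))$. Let $\mathsf F_0$ be a
number field containing the coefficients of $f$ and the values of $\omega_g'$,
$\omega_h'$ and $\vartheta'$.

We claim that if $Y\subset\cA_1$ is thin and stable under $\Aut(\C/\mathsf F)$
for a number field $\mathsf F\supset\mathsf F_0$, then $\pi_1(g)\in Y$ for only
finitely many $g$. Suppose that $\chi_g$ has conductor $p^n$ with $n$ large.
Then $\pi_1(g)_p$ is a principal series. On $1+p\Z_p$ its two characters are
$\chi_g^{\pm1}$ times a fixed character. So $\pi_1(g)$ and all its conjugates
over $\mathsf F$ lie in $\cA_1(n)$.

The unordered pair $\{\chi_g,\chi_g^{-1}\}$ has $\gg p^n$ conjugates over
$\mathsf F$. The group $\Aut(\C/\mathsf F(\mu_{p^\infty}))$ fixes this pair and
all the twisting characters. It moves $\pi_1(g)$ through
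\[ D(g)=[\mathsf F(\mu_{p^\infty})(g):\mathsf F(\mu_{p^\infty})] \]
distinct conjugates. Hence $\pi_1(g)\in Y$ implies $|Y(n)|\gg p^nD(g)$. Since
$Y$ is thin, $D(g)$ is bounded on such $g$, and the claim follows from Theorem
\ref{thm:hida}. The same claim holds for $\cA_2$ and $\mathbf h$.

The set of $\pi_2$ at which the slice of $\cV$ is not thin is stable under
$\Aut(\C/\mathsf F_0)$. It is thin by Theorem \ref{thm:A}. So it contains
$\pi_2(h)$ for only finitely many $h$. For every other $h$, the slice at
$\pi_2(h)$ is thin, and it is stable under the automorphisms that fix
$\mathsf F_0$ and the Hecke field of $\pi_2(h)$. It therefore contains
$\pi_1(g)$ for only finitely many $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By \cite[Theorem A]{Hsi}, the square of $\cL^{\mathbf f}$ at a point $(f,g,h)$
with $k\ge k_1+k_2$ and $k+k_1+k_2$ even is the central value, times a non-zero
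constant, times a modified Euler factor at $p$. That Euler factor is a ratio of
local $L$-factors and an $\varepsilon$-factor of subquotients of the self-dual
triple product.

Fix $f$ of weight $k\ge4$, and take $k_1=2$ and $k_2=k-2$. By Theorem
\ref{thm:B} there is an $h$ for which the central value is non-zero for all but
finitely many $g$. If the conductor of $\chi_g$ is large, then all eight
characters in the Weil--Deligne representation at $p$ are ramified. The local
$L$-factors are then equal to $1$, so the modified Euler factor is non-zero.
Hence $\cL^{\mathbf f}(f,g,h)\ne0$.
\end{proof}

\end{document}
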